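\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}

\theoremstyle{remark}
\newtheorem{para}{\bf}[section]
\newtheorem{rems}[para]{\bf Remarks}
\newtheorem{convention}[para]{\bf Convention}
\theoremstyle{definition}
\newtheorem{dfn}[para]{Definition}
\theoremstyle{plain}
\newtheorem{thm}[para]{Theorem}
\newtheorem{lemma}[para]{Lemma}
\newtheorem{prop}[para]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fD}{\mathfrak D}
\newcommand{\bk}{\mathbf k}
\newcommand{\bA}{\mathbf A}
\newcommand{\tK}{\tilde K}
\newcommand{\tL}{\tilde L}
\newcommand{\Kb}{\overline K}
\newcommand{\eps}{\varepsilon}
\newcommand{\Gal}{{\rm Gal}}
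\newcommand{\GL}{{\rm GL}}
\newcommand{\Fr}{{\rm Fr}}
\newcommand{\dlog}{d\log}
\newcommand{\Pf}{{\it Proof. }}

\begin{document}

\title{$p$-adic Lie Towers, $p$-divisible Groups and Fields of Norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a complete discretely valued field of mixed characteristic whose residue field has a $p$-basis with $d$ elements, and let $L|K$ be a $p$-adic Lie extension with open inertia group. The Sen operators of $L|K$ define a $p$-divisible group $\cG$. We show that the completion of $L$ is perfectoid exactly when $\cG$ has dimension $d+1$, and that the layers of the tower then converge, integrally, to the group schemes $\cG[p^N]$. We deduce that such a tower has a field of norms if and only if $\cG$ is isoclinic, and that it has one which lifts to characteristic zero if and only if $\Gal(L|K)$ has dimension $d+1$. We also exhibit a perfectoid Lie extension whose tilt is not the completed perfection of any Galois stable discretely valued field.
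\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A complete discretely valued field is called {\it $d$-big} if its residue field $k$ has characteristic $p$ and $[k:k^p]=p^d$. Let $K$ be a $d$-big field of characteristic zero, and put $r=d+1$. Our subject is a tower of finite extensions
\begin{equation}\label{tower}
K\subseteq K_0\subseteq K_1\subseteq K_2\subseteq\cdots\subseteq L=\bigcup_n K_n
\end{equation}
in which $L|K$ is Galois and $G=\Gal(L|K)$ is a $p$-adic Lie group of dimension $m\ge1$. For large $n$ the field $K_n$ is the fixed field of $G_n=\exp(p^nT)$, where $T$ is a $G$-stable lattice in $\fg={\rm Lie}\,G$. We assume that the inertia subgroup of $G$ is open. (If it is merely infinite, replace $K$ by the completion of its maximal unramified extension in $L$.)

When $d=0$, every such tower has a field of norms, by the theorems of Sen \cite{Sen} and Fontaine--Wintenberger \cite{Win}. For $d>0$, Scholl \cite{Scholl} constructs a field of norms for {\it strictly deeply ramified} towers; see also \cite{Abr,And}. The steps of these towers have degree $p^{d+1}$, whereas those of \eqref{tower} have degree $p^m$. Carter and Strauch \cite{CS} verified Scholl's condition for a Lie tower coming from Lubin--Tate deformation spaces, and asked whether its field of norms lifts to characteristic zero. We determine, for all $d$ and $m$, which towers \eqref{tower} have a field of norms, and which have one that lifts.

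Let $C$ be the completion of $\Kb$, with valuation $v$ normalized by $v(p)=1$, and write $\fa_\eps$ for the set of elements of valuation $\ge\eps$. If the completion $\widehat L$ is perfectoid, we denote its tilt by $L^\flat$ and identify $\cO_{L^\flat}/\fa_\eps$ with $\cO_L/\fa_\eps$ for $0<\eps\le1$.

\begin{dfn}\label{def}
A {\it field of norms} for \eqref{tower} is a closed, $G$-stable, $d$-big subfield $E\subseteq L^\flat$ (so $\widehat L$ is required to be perfectoid) for which there are $\eps\in(0,1]$ and integers $c$, $a_n$ such that, for all large $n$,
\begin{equation}\label{sandwich}
\cO_{K_n}\subseteq\cO_E^{1/p^{a_n}}\subseteq\cO_{K_{n+c}}\qquad\text{modulo }\fa_\eps\;.
\end{equation}
\end{dfn}

The fields of Fontaine--Wintenberger and of Scholl satisfy \eqref{sandwich} with $c=0$. Condition \eqref{sandwich} implies that the perfection of $E$ is dense in $L^\flat$, so $E$ and $L$ have the same absolute Galois group.

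Brinon \cite{Bri} attaches to $L|K$ Sen operators $\theta_0,\dots,\theta_d\in\fg\otimes C$, cf. \ref{senop}. Let $W$ be their span. After fixing a generator of $\Z_p(1)$, the classification of Scholze and Weinstein \cite[Thm.~5.2.1]{SW} gives a $p$-divisible group $\cG$ over $\cO_C$ with Tate module $T$ and Hodge--Tate filtration $W\subseteq T\otimes C$. It has height $m$ and dimension $\dim W\le r$.

For fixed $N$ and large $n$, the map $p^{-n}\log$ identifies $\Gal(K_{n+N}|K_n)$ with $T/p^NT=\cG[p^N](C)$. Hence
\[A_{n,N}=\cO_{K_{n+N}}\otimes_{\cO_{K_n}}\cO_C\qquad\text{and}\qquad B_N=\cO(\cG[p^N])\]
are both orders in the algebra of $C$-valued functions on this group, with $x\otimes a$ giving the function $g\mapsto g(x)a$.

\begin{thm}\label{A}
The following are equivalent:

{\rm (i)} $\cG$ has dimension $r$;

{\rm (ii)} $v(\fD_{K_n|K})-rn$ is bounded, where $\fD$ denotes the different;

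{\rm (iii)} $\widehat L$ is perfectoid.

\noindent If they hold, then $v(\fD_{K_n|K})-rn$ converges, and for every $N\ge1$ and every rational $\delta>0$ one has
\[p^\delta B_N\subseteq A_{n,N}\subseteq p^{-\delta}B_N\qquad\text{for all large }n\;.\]
\end{thm}

Thus the $p$-power map on the tower is governed by the Frobenius of $\cG$. We call $\cG$ {\it isoclinic} if its special fiber has only one slope. Our main result is:

\begin{thm}\label{B}
The tower \eqref{tower} has a field of norms if and only if $\cG$ is isoclinic of dimension $d+1$. In that case $a_n=mn/(d+1)+O(1)$, and any two fields of norms $E,E'$ satisfy $E'^{\,p^c}\subseteq E$ for some $c$.
\end{thm}

For $d=0$ the group $\cG$ is connected of dimension one, so the criterion always holds. For $d>0$ it can fail, and it separates towers which look very much alike.

\begin{thm}\label{D}
Let $p$ be odd, let $K$ be the completion of $\Q_p(t)$ for the Gauss valuation, and put $L_a=K(\mu_{p^\infty},t^{1/p^\infty},a^{1/p^\infty})$.

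{\rm (i)} The extension $L_{1+t}|K$ has a field of norms, with $a_n=3n/2+O(1)$.

{\rm (ii)} The field $\widehat{L}_p$ is perfectoid, but its tilt has no closed, $G$-stable, discretely valued subfield with dense perfection.
\end{thm}

We say that $E$ {\it lifts} if the action of $G$ and the $p$-power map lift to commuting actions on a Cohen ring of $E$. This is what Fontaine's theory of $(\varphi,\Gamma)$-modules requires, cf. \cite[\S2]{Scholl}. Note that $m\ge d+1$ whenever $\widehat L$ is perfectoid, by \ref{A}.

\begin{thm}\label{C}
Suppose $\widehat L$ is perfectoid.

{\rm (i)} If $m=d+1$, then \eqref{tower} is strictly deeply ramified, and Scholl's field of norms $E$ lifts. More precisely, the ring of Witt vectors of $E$ contains a Cohen ring of $E$ which is stable under $G$ and Frobenius.

{\rm (ii)} If $m>d+1$, then no field of norms for \eqref{tower} lifts.
\end{thm}

The tower of \cite{CS} in height $h$ is strictly deeply ramified and has $m=d+1=h$, so it falls under (i).

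\begin{rems}
(i) The relation between Sen operators and perfectoidness has been studied for rigid spaces, following a conjecture of Rodr\'iguez Camargo \cite{RC}. He \cite{He} proved a geometric form of (i)$\Rightarrow$(iii) in \ref{A} for valuation fields, and Qiu and Yu \cite{QY} proved the converse at type 2 points of curves over $\mathbb C_p$. Covers of abelian varieties and related rigid groups are treated in \cite{BCH}. For $\Z_p$-extensions and $d=0$, the convergence of the differents is due to Tate \cite{Tate}.

(ii) For $d=0$, lifts whose Frobenius is a power series were studied by Berger \cite{Ber} and Poyeton \cite{Poy}, and Yuan \cite{Yuan} showed that the false Tate curve extension of $\Q_p$ has no lift. These authors also allow ramified coefficient rings and powers of Frobenius, which we do not consider.

(iii) When $\cG$ is not isoclinic, \ref{B} excludes fields satisfying \eqref{sandwich}. We prove the stronger conclusion of \ref{D} (ii) only for that example.
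\end{rems}

\begin{convention}
The letter $c$ stands for a constant which may change from line to line, but which depends neither on $n$ nor on the precision $M$. A congruence modulo $p^M$ means that all entries of the difference have valuation $\ge M$. We write $G_F$ for the absolute Galois group of $F$. We often use {\it Ax's theorem} \cite{Ax}: if $F$ is henselian of rank one and mixed characteristic, and $x\in\widehat{\overline F}$ is fixed by $G_F$ modulo $p^M$, then $x$ is congruent modulo $p^{M-2}$ to an element of $F$.
\end{convention}

\section{Differentials and Sen operators}

The hypothesis on inertia is not used before \ref{sec:perf}.

\subsection{The lattice of a finite extension}

For finite extensions $K\subseteq K'\subseteq K''$, the ring $\cO_{K''}$ is a finite flat complete intersection over $\cO_{K'}$. Its module of differentials $\Omega_{K''|K'}$ has Fitting ideal $\fD_{K''|K'}$, and the sequence
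\[0\to\cO_{K''}\otimes\Omega_{K'|K}\to\Omega_{K''|K}\to\Omega_{K''|K'}\to0\]
is exact, cf. \cite[\S1]{Scholl}. If the residue extension is purely inseparable, then $\cO_{K''}$ is generated over $\cO_{K'}$ by $r$ elements, namely a uniformizer and lifts of a $p$-basis. Put $\Omega=\Omega_{\cO_{\Kb}/\cO_K}$, and let $\Omega(K')\subseteq\Omega$ be the submodule spanned by $d\cO_{K'}$.

\begin{para}{\it The auxiliary Kummer tower.}\label{aux}
Choose lifts $t_1,\dots,t_d\in\cO_K^\times$ of a $p$-basis, compatible $p^n$-th roots $t_{j,n}$ of $t_j$, and compatible primitive $p^n$-th roots of unity $t_{0,n}=\zeta_n$. For $g\in G_K$ define the column $\kappa(g)\in\Z_p^r$ by $g(t_{j,n})=\zeta_n^{\kappa_j(g)}t_{j,n}$, $0\le j\le d$. The map $\kappa$ is a chart on the Galois group $\Gamma$ of the field generated by all the $t_{j,n}$. Put
\[\tK_n=K_n(t_{0,n},\dots,t_{d,n})\;,\qquad\tL=\bigcup_n\tK_n\;.\]
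Then $\Gal(\tL|K)$ is a Lie subgroup of $G\times\Gamma$ which surjects onto $\Gamma$, and the subgroups $\Gal(\tL|\tK_n)$ agree with a Lie filtration up to a bounded shift. In particular, the span of $p^{-n}\kappa(G_{\tK_n})$ contains $p^c\Z_p^r$.

Let $e_0,\dots,e_d$ be the standard basis of the space of rows $C^r$. Define an $\cO_C$-linear map
\[\omega:C^r\to\Omega\;,\qquad\omega(p^{-n}e_j)=\dlog t_{j,n}\;.\]
For $g\in G_K$ one has
\begin{equation}\label{action}
g\,\omega(b)=\omega\big(gb+(gb\cdot\kappa(g))\,e_0\big)\;.
\end{equation}
\end{para}

The first assertion of the next lemma is well known, cf. \cite{Hyo}.

\begin{lemma}\label{upper}
The map $\omega$ is surjective, and its kernel is a lattice. Hence, for $K'|K$ finite, $\Lambda(K')=\omega^{-1}(\Omega(K'))$ is a lattice in $C^r$. One has $\Lambda(\tK_n)\subseteq p^{-n-c}\cO_C^r$.
\end{lemma}

\Pf Let $K^{(0)}$ be generated over $K$ by the $t_{i,n}$ with $i\ge1$. For $1\le j\le d$ define $K^{(j)}$ in the same way, with $t_{j,n}$ replaced by $\zeta_nt_{j,n}$. These fields are henselian and discretely valued, with perfect residue field. Put $\Omega^{(j)}=\Omega/\Omega(K^{(j)})$. By Fontaine's theorem \cite{Fon}, the map $Ce_0\to\Omega^{(j)}$ induced by $\omega$ is surjective and its kernel is a lattice. Since $\cO_{K^{(0)}}$ is generated by the $t_{i,n}$, the module $\Omega(K^{(0)})$ is $\bigoplus_{i\ge1}(C/\cO_C)e_i$. This proves the first assertion.

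Over a field with perfect residue field, Sen's ramification theorem \cite{Sen} bounds the valuation of the different of the $n$-th layer of a Lie tower by $n+c$. Applied to $\tK_nK^{(j)}|K^{(j)}$, it shows that $p^{n+c}$ kills the image of $\Omega(\tK_n)$ in $\Omega^{(j)}$. The image of $\omega(b)$ in $\Omega^{(j)}$ is that of $b_0e_0$ if $j=0$, and that of $(b_0-b_j)e_0$ otherwise. This gives the last assertion. \qed

\medskip

By the {\it index} of one lattice in another we mean the valuation of the determinant of the inclusion. Thus $v(\fD_{K''|K'})$ is the index of $\Lambda(K')$ in $\Lambda(K'')$.

\begin{para}{\it Kummer cocycles.}\label{cocycles}
Let $a\in\cO_K^\times$, choose compatible roots $a^{1/p^n}$, and let $\kappa[a]:G_K\to\Z_p$ be the Kummer cocycle. By \ref{upper} there is a unique $b(a)\in C^r$ with $\dlog a^{1/p^n}=\omega(p^{-n}b(a))$ for all $n$. For $j\ge1$ let $\partial_j$ be the continuous derivation of $K$ with $\partial_jt_i=\delta_{ij}t_i$. Its extension to $\Kb$ induces a map $\Omega\to C/p^{-c}\cO_C$ sending $\omega(b)$ to $b_j$. Therefore $b_j(a)=\partial_j(a)/a$. If $g$ fixes $\mu_{p^\infty}$, then \eqref{action} gives
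\begin{equation}\label{kummer}
\kappa[a](g)=\sum_{j\ge1}\frac{\partial_j(a)}{a}\,\kappa_j(g)+(g-1)b_0(a)\;.
\end{equation}
\end{para}

\begin{lemma}\label{trace}
Let $n$ be large, $\beta\in\tK_n^{\,r}$ and $Y\in C$. If $\beta\cdot p^{-n}\kappa(g)\equiv(g-1)Y\bmod p^M$ for all $g\in G_{\tK_n}$, then $\beta\equiv0\bmod p^{M-c}$.
\end{lemma}

\Pf Choose $s$ with $p^s\beta\equiv0\bmod p^M$, and put $K'=\tK_n(t_{0,n+s},\dots,t_{d,n+s})$. By Ax's theorem we may assume $Y\in K'$, after replacing $M$ by $M-2$. The degree $[K':\tK_n]$ divides $p^{rs}$. As $\Lambda(K')\supseteq p^{-n-s}\cO_C^r$, \ref{upper} gives $v(\fD_{K'|\tK_n})\ge rs-c$, with $c$ independent of $s$. Hence the normalized trace from $K'$ to $\tK_n$ lowers valuations by at most $c$. It kills $(g-1)Y$, so $\beta\cdot p^{-n}\kappa(g)\equiv0\bmod p^{M-c}$. Now use \ref{aux}. \qed

\subsection{Sen operators and Kummer elements}

\begin{para}{\it Sen operators.}\label{senop}
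Choose a faithful representation $\rho:G\to\GL_h(\Q_p)$. By \cite{Bri}, see also \cite[\S2]{Ohk}, there are $P\in\GL_h(C)$ and a finite extension $K^\circ|K$ inside $\tL$ such that $U_g=P^{-1}\rho(g)g(P)$ lies in $\GL_h(K^\circ)$ and depends only on the image of $g$ in $\Gamma$. After enlarging $K^\circ$, we have on $G_{K^\circ}$
\[U_g=1+\sum_j\kappa_j(g)\Theta_j+O(\kappa(g)^2)\;,\qquad U_g=\exp\Big(\sum_{j\ge1}\kappa_j(g)\Theta_j\Big)\ \text{ if }\kappa_0(g)=0\;.\]
Here $\Theta_j\in M_h(K^\circ)$, and $[\Theta_0,\Theta_j]=\Theta_j$, $[\Theta_i,\Theta_j]=0$ for $i,j\ge1$. The Sen operators are $\theta_j=P\Theta_jP^{-1}$. By \cite[Thm.~3.1]{Ohk}, the Lie algebra of the inertia group is the smallest $\Q_p$-subspace whose $C$-span contains them.

Fix a basis $T=\Z_p^m$. Let $\theta$ be the $m\times r$ matrix with columns $\theta_j$, and let $\theta^1,\dots,\theta^m\in C^r$ be its rows. The entries of $P$ and $\theta$ are fixed by $G_{\tL}$, so they lie in the completion of $\tL$. For $g\in G_{K_n}$ put $\ell_n(g)=p^{-n}\log(g|_L)\in\Z_p^m$, with coordinates $\ell_{n,i}(g)$. This is a homomorphism modulo $p^{n-c}$.

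Given $M$, for all large $n$ there is $Y\in C^m$ such that
\begin{equation}\label{sen}
\ell_n(g)\equiv\theta\cdot p^{-n}\kappa(g)+(g-1)Y\mod p^M\qquad(g\in G_{\tK_n})\;.
\end{equation}
This congruence goes back to Sen, cf. \cite[\S3]{Ohk}. To see it, note that
\[g(P)-P=\rho(g)^{-1}PU_g-P\equiv\Big(\sum_j\kappa_j(g)\theta_j-\log\rho(g)\Big)P\mod p^{2n-c}\;.\]
Choose $P_0\in\GL_h(\tL)$ with $PP_0^{-1}\equiv1\bmod p^{M+c}$. For large $n$ it is fixed by $G_{\tK_n}$. Multiply by $p^{-n}P_0^{-1}$ and apply a $\Q_p$-linear projection onto $\fg$.
\end{para}

\begin{para}{\it Kummer elements.}\label{kelts}
Let $1/e_n$ be the valuation of a uniformizer of $K_n$. For $n\ge M+c$, Hilbert's Theorem 90 provides $z_1,\dots,z_m\in K_{n+M}(\zeta_M)$ with
\[g(z_i)=\zeta_M^{\ell_{n,i}(g)}z_i\quad(g\in G_{K_n(\zeta_M)})\;,\qquad0\le v(z_i)<1/e_n\;.\]
We call them {\it Kummer elements of type $(n,M)$}. Their differentials compute the Sen operators:
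\end{para}

\begin{prop}\label{recip}
Given $M$, let $n$ be large, and write $dz_i=\omega(p^{-n-M}z_i\,b^i)$ with $b^i\in C^r$. Then $b^i\equiv\theta^i\bmod p^{M-c}$.
\end{prop}

\Pf Write $b=b^i$. Since $z_i\in\tK_{n+M}$, we have $v(b)\ge-c$ by \ref{upper}. Let $g\in G_{\tK_n}$. Differentiating the formula for $g(z_i)$ and using \eqref{action}, we get
\[gb-b+\big(gb\cdot\kappa(g)-p^n\ell_{n,i}(g)\big)e_0\equiv0\mod p^{n+M-c}\;.\]
In particular $gb\equiv b\bmod p^{n-c}$, so $b$ is congruent modulo $p^{n-c}$ to a vector in $\tK_n^{\,r}$. Dividing the coefficient of $e_0$ by $p^n$ gives
\[\ell_{n,i}(g)\equiv b\cdot p^{-n}\kappa(g)+(g-1)(p^{-n}b_0)\mod p^{M-c}\;.\]
For large $n$ the row $\theta^i$ is congruent modulo $p^M$ to a vector in $\tK_n^{\,r}$. Subtract \eqref{sen} and apply \ref{trace}. \qed

\subsection{Perfectoid towers}\label{sec:perf}

We now prove that the three conditions of \ref{A} are equivalent. By \ref{upper}, condition (ii) is equivalent to
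\begin{equation}\label{both}
p^{-n+c}\cO_C^r\subseteq\Lambda(K_n)\subseteq p^{-n-c}\cO_C^r\;.
\end{equation}

\begin{para}{\it Proof of {\rm (i)}$\Rightarrow${\rm (ii)}$\Rightarrow${\rm (iii)}.}\label{almost}
Assume (i). The rows $\theta^i$ span a lattice in $C^r$. Fix $M$ so large that, by \ref{recip}, the $b^i$ span the same lattice for all large $n$. Then $\Lambda(K_{n+M}(\zeta_M))$ contains $p^{-n-M+c}\cO_C^r$. The different of $K_{n+M}(\zeta_M)|K_{n+M}$ divides $p^M$, and \eqref{both} follows.

Next, \eqref{both} implies $\Omega_{\cO_{\Kb}/\cO_L}=0$, that is, $L$ is deeply ramified. By \cite[6.6.2, 6.6.6]{GR} the field $\widehat L$ is then perfectoid, and its finite extensions are almost \'etale. We record two consequences: $e_n\to\infty$, and $v(\fD_{FK_n|K_n})\to0$ for every finite extension $F|K$. \qed
\end{para}

\begin{para}{\it Proof of {\rm (iii)}$\Rightarrow${\rm (i)}.}
Suppose $\dim W<r$. Then there is a nontrivial relation $\sum\alpha_j\Theta_j=0$ over $K^\circ$. If $\alpha_0\ne0$, the commutation relations force all $\Theta_j$ to vanish, which is impossible since inertia is infinite. So $\alpha_0=0$, and $\partial=\sum_{j\ge1}\alpha_j\partial_j$ is a derivation of $\Kb$ which is nonzero on $K$. We will show that $\partial$ is bounded on $\cO_L$. This contradicts (iii): if every element of $\cO_L$ has the form $x^p+px'$ with $x,x'\in\cO_L$, then a bounded derivation is zero.

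Consider the ring homomorphism $\phi=\exp(y\partial):\Kb\to\Kb[[y]]$. On a given finite extension of $K^\circ$ it converges on some closed disc around $y=0$. On such a disc $\phi(x)$ is invertible for $x\ne0$, so its Gauss norm is $|x|$. It therefore suffices to find one disc which works for all the fields $K^\circ K_n$.

Let $n$ be large, and suppose that $\phi$ converges on $K^\circ K_n$ for $v(y)\ge s_n\in\Q$. We claim that one can take $s_{n+1}=s_n+p^{c-n}$, with $c$ independent of $s_n$. This will finish the proof.

Rescale $y$ so that the disc is the unit disc. Let $F$ be a sufficiently large finite extension of the completion of $K^{(0)}$, let $\cF$ be the completion of $F(y)$ for the Gauss valuation, and let $H=G_{\cF\overline F}$. The map $\phi$ embeds $K^\circ K_n(\mu_{p^\infty})$ isometrically into $\cF\overline F$ and fixes the roots of unity. Extend it to an embedding $C\to\widehat{\overline\cF}$. This gives a homomorphism $H\to G_{K^\circ K_n(\mu_{p^\infty})}$.

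Formula \eqref{kummer} for the $1$-big field $\cF$ says that $\kappa[f]$ is cohomologous on $H$ to $(yf'/f)\kappa[y]$, for every unit $f$. For $f=\phi(t_j)$ the coefficient $yf'/f$ is $\phi(\alpha_j)$ times a factor independent of $j$. Hence, on $H$,
\[\sum_{j\ge1}\kappa_j(g)\phi(\Theta_j)=(g-1)Y\;,\qquad Y=\sum_{j\ge1}Y_j\,\phi(\Theta_j)\;,\]
and by Ax's theorem we may take $v(Y_j)\ge-2$. The $\Theta_j$ with $j\ge1$ commute and are nilpotent. So $P'=\phi(P)\exp(-Y)$ satisfies $g(P')=\rho(g)^{-1}P'$, and both $P'$ and its inverse have entries of valuation $\ge-c$. Now $\rho(g)\equiv1\bmod p^{n-c}$. After multiplying $P'$ on the right by an $H$-invariant matrix, we may thus assume $P'\equiv1\bmod p^{n-c}$. Then $(g-1)P'\equiv-\log\rho(g)\bmod p^{2n-c}$. Consequently $\ell_n$ is a coboundary on $H$ modulo $p^M$, where $M=n-c$.

Let $z_i$ be Kummer elements of type $(n,M)$, and put $a=z_i^{p^M}\in K_n(\zeta_M)$ and $f=\phi(a)/a=1+\sum_{k\ge1}f_ky^k$. Then $\kappa[f]\equiv\ell_{n,i}\bmod p^M$, so $(yf'/f)\kappa[y]$ is a coboundary modulo $p^M$. The normalized trace of $\cF\overline F(y^{1/p^M})|\cF\overline F$ does not lower valuations. The argument of \ref{trace} therefore gives $v(kf_k)\ge M-2$ for all $k$. Thus $v(f_k)\ge3$ unless $p^{M-4}$ divides $k$, and always $v(f_k)\ge0$. On the disc $v(y)\ge3p^{4-M}$ we have $f\equiv1\bmod p^3$, so $\phi(a^{1/p})=a^{1/p}f^{1/p}$ converges there. The elements $z_i^{p^{M-1}}$ generate $K_{n+1}(\zeta_M)$ over $K_n(\zeta_M)$, and the claim follows. \qed
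\end{para}

\section{The $p$-divisible group of the tower}

In this section and the next two we assume that the equivalent conditions of \ref{A} hold. We will show that, for large $n$, elements of $\cO_{K_n}$ have approximate Taylor expansions in $r$ variables. In the limit, the expansions of the Kummer elements identify the polydisc with a component of $\cG$.

\subsection{Taylor expansions and limits}

Call a finite extension $F|K$ {\it good} if the residue extension of $FL|F$ is purely inseparable. Since inertia is open, every finite extension is contained in a good one.

\begin{lemma}\label{taylor}
Let $F$ be good and $M\ge1$. For all large $n$ the following holds. If $x=(x_1,\dots,x_r)$ generates $\cO'=\cO_{FK_n}$ over $\cO_F$, and $Q\in\cO_F[X_1,\dots,X_r]$ vanishes at $x$, then $Q(x+y)\in(p,y)^M\cO'[[y_1,\dots,y_r]]$.
\end{lemma}

\Pf For $i\le n$ put $\cO_i=\cO_{FK_i}$, and let $J_i$ be the kernel of the surjection
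\[\cO'[[y]]\to\cO'\otimes_{\cO_i}\cO'\;,\qquad y\mapsto x\otimes1-1\otimes x\;,\]
where scalars act on the second factor. Every $J_i$ contains $Q(x+y)$. The target is a complete intersection of dimension one, so $J_i$ is generated by $r$ elements.

For $j<i$ let $I$ be the kernel of $\cO_i\otimes_{\cO_j}\cO'\to\cO'$. As $\cO'$ is flat over $\cO_i$, we have $J_i/J_j=\cO'\otimes_{\cO_i}I$, whence
\[J_i/(J_j+(y)J_i)=I/I^2=\Omega_{FK_i|FK_j}\otimes\cO'\;.\]
By \eqref{both} and \ref{almost}, this module becomes free of rank $r$ modulo $p$ when $j$ is large and $i\ge j+c$. A surjection $(\cO'/p)^r\to(\cO'/p)^r$ is bijective, so $J_j$ has zero image in $J_i/(p,y)J_i$. Thus $J_j\subseteq(p,y)J_i$. Iterate this $M$ times. \qed

\begin{para}{\it Ultrapowers.}\label{ultra}
Let $\cU$ be a nonprincipal ultrafilter on the set of indices $n$. Let $C^*$ be the ring of bounded sequences in $C$, modulo those with $\lim_\cU v(x_n)=\infty$. It is a complete algebraically closed extension of $C$, with valuation $\lim_\cU v(x_n)$. We denote its valuation ring by $\cO^*$ and the class of a sequence by $\lim x_n$. (For another use of ultrapowers in the study of perfectoid fields, see \cite{JK}.)

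Let $A_n$ be lattices in a finite-dimensional $C$-vector space, all lying between two fixed lattices. The limits of bases of the $A_n$ form a basis of an $\cO^*$-lattice $\lim A_n$, and indices pass to the limit. If $\lim A_n=B\otimes\cO^*$ for every $\cU$, then for each $\delta>0$ one has $p^\delta B\subseteq A_n\subseteq p^{-\delta}B$ for all large $n$.
\end{para}

\begin{para}{\it The generic fiber of $\cG$.}\label{generic}
By \cite{Far} and \cite[\S5.2]{SW}, the rigid generic fiber of $\cG$ is the closed analytic subgroup
\[\cG^{\rm rig}=\{z\in(\widehat{\mathbb G}_m^{\rm rig})^m\;|\;\log z\in W\}\;.\]
Its $p^N$-torsion is $S=\mu_{p^N}^m$, and $g\in G_n/G_{n+N}$ corresponds to $\zeta_N^{\ell_n(g)}\in S$. By \cite[Prop.~2]{Tate}, the index of $B_N$ in the ring of all functions $S\to\cO_C$ is $\frac12|S|\,rN$. The index of $A_{n,N}$ is $\frac12|S|\,v(\fD_{K_{n+N}|K_n})$.
\end{para}

\subsection{End of the proof of Theorem \ref{A}}

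Fix $N$ and $\cU$. Put $A^*=\lim A_{n-N,N}$ and $\alpha(n)=v(\fD_{K_n|K})-rn$.

\begin{para}{\it Choices.}
Fix finitely many linear forms $\lambda\in\cO_C^m$ which cut out $W$. For each $M$ choose a good field $F_M$ which contains $\zeta_M$ and the entries of approximations $\lambda'\equiv\lambda\bmod p^M$. Let $M=M(n)$ tend to infinity so slowly that the following hold for large $n$, with $F=F_M$ and $K_i'=FK_i$:
\begin{itemize}
\item $F\cap L\subseteq K_{n-N}$, and $v(\fD_{K_i'|K_i})\le1/M$ for $i=n-N$ and $i=n$;
\item $e_{n-M}\ge M$ and $p^n\Lambda(F)\subseteq p^M\cO_C^r$;
\item the conclusion of \ref{taylor} holds, and \ref{recip} applies to type $(n-M,M)$.
\end{itemize}
Then $\Gal(K_n'|K'_{n-N})=S$. The order $A_n'=\cO_{K_n'}\otimes_{\cO_{K'_{n-N}}}\cO_C$ contains $A_{n-N,N}$ with index tending to $0$. Hence $\lim A_n'=A^*$.

Let $x=(x_1,\dots,x_r)$ generate $\cO_{K_n'}$ over $\cO_F$, and let $z_1,\dots,z_m\in\cO_{K_n'}$ be Kummer elements of type $(n-M,M)$. Write $z_i=Q_i(x)$ with $Q_i\in\cO_F[X]$, and $dz_i=\omega(p^{-n}z_ib^i)$. All these objects depend on $n$. If $g_s$ is the automorphism corresponding to $s\in S$, then $g_s(z_i)=s_iz_i$. For $s\in S$ define, coefficient by coefficient,
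\[Z^s_i(y)=\lim\;Q_i(g_sx+y)/z_i\;.\]
Since $v(z_i)\to0$, this series lies in $\cO^*[[y]]$. Moreover $Z^s(0)=s$.
\end{para}

\begin{lemma}\label{maps}
$Z^s$ maps the open unit polydisc to $\cG^{\rm rig}_{C^*}$.
\end{lemma}

\Pf We have $\sum\lambda_i\theta^i=0$, so $\sum\lambda_i'b^i\equiv0\bmod p^{M-c}$ by \ref{recip}. By \eqref{both},
\[\sum_i\lambda_i'\Big(\prod_{k\ne i}z_k\Big)dz_i\;\in\;p^{M-c}\,\Omega(K_n)\subseteq p^{M-c}\,\Omega(K_n')\;.\]
By faithful flatness this form is divisible by $p^{M-c}$ in $\Omega_{K_n'|K}$, hence in $\Omega_{K_n'|F}$. Let $I\subseteq\cO_F[X]$ be the ideal of $x$. Then the polynomial form $\sum_i\lambda_i'(\prod_{k\ne i}Q_k)\,dQ_i$ vanishes modulo $p^{M-c}$, $I$ and $dI$. Substitute $X=g_sx+y$. By \ref{taylor}, conjugated by $g_s$, the result vanishes modulo $(p,y)^{M-c}$. In the limit $\sum\lambda_i\dlog Z_i^s=0$. As $\log Z^s(0)=0$, we get $\sum\lambda_i\log Z_i^s=0$. \qed

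\begin{lemma}\label{incl}
One has $B_N\otimes\cO^*\subseteq A^*$. Consequently $\lim_\cU(\alpha(n)-\alpha(n-N))\le0$, with equality if and only if $A^*=B_N\otimes\cO^*$.
\end{lemma}

\Pf The ring $A^*$ is a product of local rings, so we may argue on the local factor at a point $s\in S$. The algebra $A^*$ is generated by the $r$ coordinates of the function
\[y(s')=\lim\,(g_{s'}x-g_sx)\;,\]
because monomials of bounded degree span each $A_n'$. The local factor at $s$ is thus the restriction of $A^*$ to $S_s=\{s'\;|\;v(y(s'))>0\}$. For $s'\in S_s$ we can pass to the limit in $Q_i(g_{s'}x)/z_i=s_i'$, and find $Z^s(y(s'))=s'$.

Let $f\in B_N$. Extend $f$ to a function $\tilde f$, bounded by $1$, on the component of $\cG^{\rm rig}$ through $s$. By \ref{maps}, $\tilde f\circ Z^s$ is analytic and bounded by $1$ on the open polydisc, so it lies in $\cO^*[[y]]$. Its value at $y(s')$ is $f(s')$. Hence $f|_{S_s}$ is a limit of polynomials in $y$ over $\cO^*$, and so belongs to the local factor. The second assertion follows by comparing indices, cf. \ref{generic}. \qed

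\medskip

Write the identity component of $\cG$ as ${\rm Spf}\,\cO_C[[u_1,\dots,u_r]]$. For $s=1$ the map $Z^1$ is given by $r$ series $u_j(y)\in\cO^*[[y]]$ without constant term. Let $J\in M_r(\cO^*)$ be their Jacobian matrix at $0$.

\begin{lemma}\label{jac}
$v(\det J)=\lim_\cU\alpha(n)-\alpha_0$, where $\alpha_0$ depends neither on $\cU$ nor on $N$.
\end{lemma}

\Pf The tangent map of $\cG^{\rm rig}\subseteq(\widehat{\mathbb G}_m^{\rm rig})^m$ has image $W$. Its matrix in the coordinates $u$ is therefore $\theta V$ for a fixed $V\in\GL_r(C)$, and the Jacobian matrix of $Z^1$ at $0$ is $\theta VJ$.

Write $dx_k=\omega(p^{-n}\xi^k)$, and let $\xi_n$ be the matrix with rows $\xi^k$. These rows and $p^n\Lambda(F)\subseteq p^M\cO_C^r$ generate $p^n\Lambda(K_n')$, which lies between $p^c\cO_C^r$ and $p^{-c}\cO_C^r$. So for large $n$ the rows form a basis of it, and
\[v(\det\xi_n)=\alpha_1-\alpha(n)+o(1)\;,\]
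where $\alpha_1$ is the valuation of the determinant of a basis of $\ker\omega$.

Modulo $\Omega(F)$ we have $dz_i=\sum_k\frac{\partial Q_i}{\partial X_k}(x)\,dx_k$. Hence $z_ib^i\equiv\sum_k\frac{\partial Q_i}{\partial X_k}(x)\,\xi^k\bmod p^M$. In the limit this reads $\theta=\theta VJ\cdot\lim\xi_n$. As $\theta$ has rank $r$, we get $VJ\cdot\lim\xi_n=1$. Take $\alpha_0=\alpha_1+v(\det V)$. \qed

\begin{para}{\it Conclusion.}
Since $J$ is integral for every $\cU$, \ref{jac} gives $\liminf\alpha(n)\ge\alpha_0$. Now take $N=1$, and choose $\cU$ with $\lim_\cU\alpha(n)=\limsup\alpha(n)$. Then $\lim_\cU(\alpha(n)-\alpha(n-1))\ge0$, so $A^*=B_1\otimes\cO^*$ by \ref{incl}. Let $A^*_1$ be its local factor at $s=1$. The composite
\[\cO^*[[u]]\to\cO^*[[y]]\to A^*_1\]
is then the restriction from the identity component of $\cG$ to its $p$-torsion. It induces an isomorphism on the cotangent spaces of the special fibers. So $J$ is invertible, and $\limsup\alpha(n)=\alpha_0$.

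Hence $\alpha(n)$ converges. By \ref{incl} we now have $A^*=B_N\otimes\cO^*$ for all $N$ and all $\cU$. In view of \ref{ultra}, this proves \ref{A}. \qed
\end{para}

\section{Existence of fields of norms}

\subsection{The residue fields of the limit}

Let $\bk$ be the residue field of $C^*$. A sequence with $\lim_\cU v(x_n)\ge0$ has a {\it residue} in $\bk$, which is nonzero when $\lim_\cU v(x_n)=0$. Let $\bk_N\subseteq\bk$ be the field of residues of sequences $x_n\in K_{n+N}$.

\begin{lemma}\label{res}
{\rm (i)} There are isomorphisms $\bk_N\otimes_{\bk_0}\bk\simeq B_N\otimes\bk$, compatible with the inclusions as $N$ varies. In particular $[\bk_N:\bk_0]=p^{mN}$.

{\rm (ii)} $[\bk_0:\bk_0^p]\le p^r$.

{\rm (iii)} Let $X_n\subseteq\cO_C$ and $X_n'\subseteq C$ be nonempty. Suppose that, for every $\cU$, every residue of a sequence in $\prod X_n$ is the residue of a sequence in $\prod X_n'$. Then there is $\eps>0$ with $X_n\subseteq X_n'+\fa_\eps$ for all large $n$.
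\end{lemma}

\Pf (i) If $(b_i)$ is a basis of $\cO_{K_{n+N}}$ over $\cO_{K_n}$, then $v(\sum x_ib_i)$ and $\min v(x_i)$ differ by less than $1/e_n$, for $x_i\in K_n$. So the residues of the $b_i$ form a basis of $\bk_N$ over $\bk_0$. Comparing structure constants, we get $\bk_N\otimes_{\bk_0}\bk=(\lim A_{n,N})\otimes\bk$. Now apply \ref{A}.

(ii) The ring $\cO_{K_n}/p$ is spanned over its subring of $p$-th powers by $p^r$ monomials, and every element of $\bk_0$ is a quotient of residues of integral sequences.

(iii) Otherwise there are $x_n\in X_n$, for infinitely many $n$, such that $\sup_{x'\in X_n'}v(x_n-x')$ has upper limit $\le0$. An ultrafilter containing this set of indices gives a contradiction. \qed

\subsection{Necessity and uniqueness}

Let $E$ be a field of norms. For large $n$, \eqref{sandwich} places the value group and the residue field of $E^{1/p^{a_n}}$ between those of $K_n$ and $K_{n+c}$. Comparing degrees gives $ra_n=mn+O(1)$.

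It follows from \eqref{sandwich} that $\cO_{K_{n+N}}^{p^a}\subseteq\cO_{K_n}+\fa_\eps$ for $a=\lceil mN/r\rceil+c$, with $c$ independent of $N$. Thus $\bk_N^{p^a}\subseteq\bk_0$. By \ref{res} (i), $\cG_\bk[p^N]$ is killed by the $a$-th iterate $\Fr^a$ of Frobenius. If $\cG_\bk$ has a $p$-divisible subgroup of height $m'$ and dimension $r'$, we obtain $m'N\le r'a$ for all $N$, so $r'/m'\ge r/m$. No slope is smaller than the average slope $r/m$. Hence $\cG$ is isoclinic.

If $E'$ is a second field of norms, with exponents $a_n'$, then $a_n'-a_n$ is bounded. So $\cO_{E'}\subseteq\cO_E^{1/p^c}+\fa_{\eps p^{a_n'}}$ for all large $n$. Since $E$ is closed, $E'^{\,p^c}\subseteq E$.

\subsection{Construction in the isoclinic case}

Suppose that $\cG$ is isoclinic, and put $q=p^m$. The $q$-power map need not carry $\cO_{K_{n+r}}$ into $\cO_{K_n}$, even modulo $\fa_\eps$, so we first enlarge these rings. The device is modelled on the construction of stable lattices in isocrystals, cf. \cite{Zink}.

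\begin{lemma}\label{field}
Let $\fd\subseteq\bk$ be the compositum of the fields $\bk_{ri}^{q^i}$, $i\ge0$, and let $\fd'$ be the compositum of the fields $\bk_{r+ri}^{q^i}$, $i\ge0$. There are integers $h$ and $\nu$, independent of $\cU$, such that $\fd$ is generated by the fields with $i\le h$, and $[\fd:\bk_0]=\nu$. Moreover $\fd'^{\,q}=\fd$.
\end{lemma}

\Pf By the Dieudonn\'e--Manin classification, $\cG_\bk$ is connected and admits an isogeny to a $p$-divisible group on which $p^r$ and $\Fr^m$ have the same kernel. The kernel of this isogeny is killed by some $\Fr^c$. So $\Fr^{mi+c}$ kills $\cG_\bk[p^{ri}]$ for all $i$. By \ref{res} (i), $(x\otimes1-1\otimes x)^{p^cq^i}=0$ for $x\in\bk_{ri}$, which means $x^{p^cq^i}\in\bk_0$. Thus $\fd^{p^c}\subseteq\bk_0$, and $\fd|\bk_0$ is finite by \ref{res} (ii).

The degree over $\bk_0$ of the compositum of the fields with $i\le h$ is the dimension of the subalgebra of $B_{rh}\otimes\bk$ generated by the $q^i$-th powers of elements of $B_{ri}$, $i\le h$. It does not depend on $\cU$. This proves the first assertion.

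Applying it to the ultrafilter shifted by $r$, we get $\fd'\subseteq\bk'=\bk_{r+rh}$ and $[\fd':\bk_r]=\nu$. By \ref{res} (ii) we have $[\fd':\fd'^{\,q}]\le q^r$. Therefore
\[[\bk':\fd'^{\,q}]\le q^{rh}q^r/\nu=[\bk':\fd]\;.\]
As $\fd'^{\,q}\subseteq\fd$, the two fields are equal. \qed

\begin{para}{\it The rings $\overline D_n$.}
Let $\Pi_n$ be the set of products $\prod_{i=0}^hx_i^{q^i}$ with $x_i\in\cO_{K_{n+ri}}$. Choose $\nu$ elements of $\Pi_n$ whose exterior product in $\bigwedge^\nu_{\cO_{K_n}}\cO_{K_{n+rh}}$ has the smallest possible valuation. Let $D_n$ be their $K_n$-span, and put $D_n^+=D_n\cap\cO_L$.

Fix $\cU$. The residues of sequences in $\prod\Pi_n$ span $\fd$ over $\bk_0$. So the minimal valuation above tends to $0$ along $\cU$, and the residues of the chosen elements form a basis of $\fd$. Consequently $\fd$ is exactly the set of residues of sequences in $\prod D_n$. Likewise $\fd'$ is the set of residues of sequences in $\prod D_{n+r}$. Any sequence of elements of $G$ preserves all the fields $\bk_N$, hence also $\fd$.

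We now apply \ref{res} (iii) and \ref{field}. There is $\eps\in(0,1]$ such that, for all large $n$, the sets $\cO_{K_n}$, $D_n^+\cdot D_n^+$, $G\cdot D_n^+$ and $(D_{n+r}^+)^q$ are contained in $D_n^++\fa_\eps$, and $D_n^+\subseteq(D_{n+r}^+)^q+\fa_\eps$. In other words, the image $\overline D_n$ of $D_n^+$ in $\cO_L/\fa_\eps$ is a $G$-stable subring, and
\begin{equation}\label{Dn}
\overline D_{n+r}^{\,q}=\overline D_n\;,\qquad\cO_{K_n}\subseteq\overline D_n\subseteq\cO_{K_{n+rh}}\ \text{ modulo }\fa_\eps\;.
\end{equation}
\end{para}

\begin{para}{\it End of the proof of Theorem \ref{B}.}
For a large $j_0$ put
\[R=\varprojlim_{j\ge j_0}\overline D_{rj}\;\subseteq\;\varprojlim\cO_L/\fa_\eps=\cO_{L^\flat}\;,\]
with transition maps $x\mapsto x^q$. This is a closed $G$-stable subring. By \eqref{Dn}, the image of $R^{1/q^j}$ modulo $\fa_\eps$ is $\overline D_{rj}$.

We show that $R$ is the valuation ring of its fraction field $E$. Let $x,y\in R$, with $y\ne0$ and $w=x/y\in\cO_{L^\flat}$. Let $x_j,y_j\in D^+_{rj}$ and $w_j\in\cO_L$ represent their $q^j$-th roots. Then $v(y_j)\to0$. So, for any ultrafilter containing the set of indices $n=rj$, the residue of $(w_j)$ is a quotient of elements of $\fd$, and lies in $\fd$. By \ref{res} (iii) there is $\eps'>0$ with $w_j\in D_{rj}^++\fa_{\eps'}$ for all large $j$. Choose $i$ with $q^i\eps'\ge\eps$. Raising to the power $q^i$ shows that the class of $w_{j-i}$ lies in $\overline D_{r(j-i)}$ for all large $j$. Hence $w\in R$.

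Thus $E$ is a closed $G$-stable subfield with $\cO_E=R$. By \eqref{Dn} it satisfies \eqref{sandwich} with $a_n=m\lceil n/r\rceil$. This implies that its valuation is discrete, and that the residue field of $E^{1/p^{a_n}}$ lies between those of $K_n$ and $K_{n+c}$. So $E$ is $d$-big. \qed
\end{para}

\section{Does the field of norms lift to characteristic zero?}

\subsection{Towers of dimension $d+1$}

Assume $m=r$. Then $W=C^m$ and $\cG=\mu_{p^\infty}^r$.

\begin{para}{\it Scholl's field.}\label{scholl}
The module $\Omega_{K_{n+1}|K_n}\otimes\cO_C$ is $I/I^2$, where $I$ is the augmentation ideal of $A_{n,1}$. By \ref{A} its elementary divisors tend to those of the corresponding module for $\mu_p^r$, which is $(\cO_C/p)^r$. So, for a fixed $\xi\in L$ with $0<v(\xi)<1$ and large $n$, the module $\Omega_{K_{n+1}|K_n}$ surjects onto $(\cO_{K_{n+1}}/\xi)^r$. Since $[K_{n+1}:K_n]=p^r$, this says that the tower is strictly deeply ramified.

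By \cite[\S1.3]{Scholl}, $\cO_E=\varprojlim\cO_{K_n}/\xi$ defines a field of norms with $a_n=n$ and $c=0$. Moreover, if $L'=FL$ with $F|K$ finite Galois, then the field $E'$ of the tower $(FK_n)$ is Galois over $E$ with group $\Gal(L'|L)$. For small $\eps$ and large $n$, the map $x\mapsto(x^{1/p^n})^\sharp$ induces an isomorphism
\[\iota_n:E^\times/(1+\fa_{\eps p^n})\stackrel{\simeq}{\longrightarrow}K_n^\times/(1+\fa_\eps)\;.\]
One has $\iota_{n+1}(x)^p=\iota_n(x)$ in $\widehat L^\times/(1+\fa_\eps)$.
\end{para}

\begin{lemma}\label{basis}
Let $M\ge1$, and suppose $\zeta_{M+1}\in L$. There is a $p$-basis $w_1,\dots,w_r$ of $E$, unique modulo $(E^\times)^{p^M}$, with the following property: for large $n$, $\iota_n(w_i)$ is represented by an element of $K_n^\times$ whose Kummer character modulo $p^M$ is $\ell_{n,i}$. The group $\Delta_M$ generated by the $w_i$ and $(E^\times)^{p^M}$ is $G$-stable.
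\end{lemma}

\Pf Let $a_{n,i}\in K_n^\times/(K_n^\times)^{p^M}$ correspond to $\ell_{n,i}$. If $z_i$ is a Kummer element of type $(n,M+1)$, then $z_i^{p^M}$ represents $a_{n+1,i}$, and its $p$-th power represents $a_{n,i}$. So the classes
\[\iota_n^{-1}(a_{n,i})\in E^\times/(E^\times)^{p^M}(1+\fa_{\eps p^n})\]
are compatible. As $E$ is complete and $(E^\times)^{p^M}$ is closed, they come from a unique class $w_i\in E^\times/(E^\times)^{p^M}$.

The $a_{n,i}$ generate the subgroup which corresponds to $K_{n+M}|K_n$ by Kummer theory, and this subgroup is $G$-stable. Hence each group $\Delta_M(1+\fa_{\eps p^n})$ is $G$-stable. Their intersection is $\Delta_M$, because $\Delta_M$ is closed.

Choose representatives $a_{n,i}$ in the classes $\iota_n(w_i)$. Their valuations tend to $0$. Let $\bar z_i\in\bk_1^\times$ be the residue of $(a_{n,i}^{1/p})_n$. Under \ref{res} (i), $\bar z_i\otimes\bar z_i^{-1}$ is the $i$-th coordinate on $\mu_p^r$. So the monomials $\bar z^I$, $I\in\{0,\dots,p-1\}^r$, are linearly independent over $\bk_0$. Suppose $\sum u_I^pw^I=0$ is a nontrivial relation in $E$. Taking $p^{n+1}$-th roots and then residues gives a nontrivial relation among the $\bar z^I$, since $v(u_I^{1/p^n})\to0$ whenever $u_I\ne0$. Thus the $w_i$ form a $p$-basis. \qed

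\begin{para}{\it Proof of Theorem \ref{C} {\rm (i)}.}
Suppose first that $\zeta_{M+1}\in L$. Let $\bA_M$ be the subring of the truncated Witt ring $W_M(E)$ generated by $W_M(E^{p^M})$ and the Teichm\"uller lifts of the elements of $\Delta_M$. It is stable under $G$ and Frobenius.

We check that $\bA_M$ is a Cohen ring modulo $p^M$. Take a Cohen ring $\mathbf B$ of $E$, lifts $\tilde w_i$ of the $w_i$, and the Frobenius lift with $\tilde w_i\mapsto\tilde w_i^p$. It defines an embedding $\mathbf B/p^M\to W_M(E)$ which sends $\tilde w_i$ to $[w_i]$. For any lift $\tilde x$ of $x\in E$, this embedding sends $p^j\tilde x^{p^{M-j}}$ to $V^j[x^{p^M}]$. So its image contains $\bA_M$. Since $\bA_M$ surjects onto $E$, it equals the image.

In general, apply this construction to $L'=L(\zeta_{M'})$ with $M'>M$, obtaining $\bA_M'\subseteq W_M(E')$. Let $\bA_M$ be the ring of invariants of $\Gal(E'|E)$. The quotients $p^j\bA_M'/p^{j+1}\bA_M'$, $j<M$, are isomorphic to $E'$ and have no higher cohomology. So $\bA_M$ is a Cohen ring of $E$ modulo $p^M$, stable under $G$ and Frobenius.

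The $w_i$ do not change when $L'$ is enlarged, and an inclusion of truncated Cohen rings with the same residue field is an equality. Hence $\bA_M$ is independent of $M'$. Since $\Delta_{M+1}\subseteq\Delta_M$, the ring $\bA_{M+1}$ maps into, hence onto, $\bA_M$. The required Cohen ring is $\varprojlim\bA_M$. \qed
\end{para}

\subsection{Towers of larger dimension}

Let $E\subseteq C^\flat$ be a complete discretely valued field with a finite $p$-basis $(w_i)$. For isometric embeddings $f,f':E\to C^\flat$ put
\[\mu(f,f')=\inf_{x\in E^\times}v\Big(\frac{f(x)}{f'(x)}-1\Big)\;,\qquad s(f,f')=\min_iv\Big(\frac{f(w_i)}{f'(w_i)}-1\Big)\;.\]
We omit $f'$ when it is the inclusion. If $g$ belongs to the wild inertia group of $K$ and preserves $E$, then $\mu(g)>0$, because the valuation is discrete. Since $(g-1)^p=g^p-1$, we have $\mu(g^{p^n})\ge p^n\mu(g)$.

\begin{lemma}\label{control}
There is a constant $c$, depending only on $E$ and $(w_i)$, such that $\mu\le s\le\mu+c$ whenever $\mu>c$.
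\end{lemma}

\Pf By the equivalence of norms over $E^p$, every $x\in E$ is a sum of terms $u_I^pw^I$ of valuation $\ge v(x)-c$. Hence $\mu\ge\min(p\mu,s)-c$. If $c<\mu<\infty$, then $p\mu-c>\mu$, and so $\mu\ge s-c$. \qed

\begin{para}{\it Proof of Theorem \ref{C} {\rm (ii)}.}
Let $E$ be a field of norms which lifts, and let $\varphi$ be the Frobenius lift. We use the divided Frobenius on differentials, which is also the starting point of \cite{Yuan}. The map $\varphi^*/p$ induces a $p$-linear operator $\Phi$ on $\Omega_{E/\mathbb F_p}$ which commutes with $G$. The form $\Phi(dx)$ differs from $x^{p-1}dx$ by an exact form. So $\Phi$ takes values in closed forms and is a section of the Cartier operator. For a $p$-basis $(x_i)$ of $E$, the Cartier operator sends $\bigwedge\Phi(dx_i)$ to $\bigwedge dx_i\ne0$. Hence the linearization of $\Phi$ is bijective.

The fixed points of $\Phi$ over $E^{\rm sep}\subseteq C^\flat$ therefore form an $\mathbb F_p$-vector space $U$ of dimension $r$ which spans all differentials, and $G_K$ acts on $U$. Let $E'|E$ be the finite extension over which the elements of $U$ are defined; it is $G_K$-stable. The elements of $U$ are closed and fixed by the Cartier operator. By Cartier's theorem, $U$ has a basis $\dlog w_1,\dots,\dlog w_r$ with $w_i\in E'$. The $w_i$ form a $p$-basis of $E'$, which we use to define $s$.

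Choose $g$ in the wild inertia group whose image in $G$ has infinite order. Replacing $g$ by a power, we may assume that $g$ fixes $U$ and that $s=s(g)<\infty$ is as large as we wish. Then $g(w_i)/w_i=b_i^p$ with $b_i\in E'$ and $v(b_i-1)\ge s/p$. We have
\[\frac{g^p(w_i)}{w_i}=\Big(\frac{g(w_i)}{w_i}\Big)^p\cdot\prod_{k=0}^{p-1}\Big(\frac{g^k(b_i)}{b_i}\Big)^p\;.\]
By \ref{control}, $v(g^k(b_i)/b_i-1)\ge v(b_i-1)+\mu(g)\ge s/p+s-c>s$. Hence $s(g^p)=ps$, and by induction $s(g^{p^n})=p^ns$.

The $x_i$ also form a $p$-basis of $E'$, so \ref{control} gives $\min_iv(g^{p^n}x_i-x_i)\le p^ns+c$. On the other hand, $g^{p^n}$ fixes $K_{n-c}$. By \eqref{sandwich} and \ref{B}, this minimum is at least $p^{mn/r-c}$ for large $n$. Therefore $m\le r$. \qed
\end{para}

\section{Two Kummer extensions}

We prove \ref{D}. Here $d=1$ and $t_1=t$. Both Galois groups are isomorphic to $\Z_p^\times\ltimes\Z_p^2$, so $m=3$ and $r=2$.

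\subsection{The extension $L_{1+t}$}

Put $a=1+t$, and use $(\kappa_0,\kappa_1,\kappa[a])$ as coordinates on $G$. For large $n$, the elements $\zeta_{n+M}$, $t^{1/p^{n+M}}$, $a^{1/p^{n+M}}$ are Kummer elements of type $(n,M)$. By \ref{recip} and \ref{cocycles},
\[W=\Big\{(x_0,x_1,x_2)\in C^3\;\Big|\;x_2=b_0(a)x_0+\frac{t}{1+t}\,x_1\Big\}\;.\]
This plane contains no nonzero vector of $\Q_p^3$. Indeed, such a vector would have $x_0\ne0$, which forces $b_0(a)\in K$. Then \eqref{kummer} would give $\kappa[a]=\frac t{1+t}\kappa_1$ on $G_{K(\mu_{p^\infty})}$, which is absurd.

In particular $W$ is not defined over $\Q_p$, so the inertia group is open by \ref{senop}. Also, $\cG$ has no subgroup isomorphic to $\mu_{p^\infty}$. Its dual is therefore connected of dimension one, hence isoclinic. So $\cG$ is isoclinic, and \ref{B} applies. \qed

\subsection{The extension $L_p$}

Write $L=L_p$. Let $F_0$ be the tilt of the completion of $\Q_p(\mu_{p^\infty},p^{1/p^\infty})$. Put $X=(\zeta_n)_n-1\in F_0$ and $u=(t^{1/p^n})_n$, and let $F_1$ be the completion of $F_0(u)$ for the Gauss valuation. Then $\widehat L$ is perfectoid, and $L^\flat$ is the completed perfection of $F_1$. It is the completed orthogonal direct sum of the spaces $F_1u^a$, $a\in\Z[1/p]\cap[0,1)$.

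For $y\in L^\flat$ with $v(y)>0$, let $\phi_y$ be the isometric $F_0$-algebra endomorphism of $L^\flat$ with $\phi_y(u^a)=u^a(1+y)^a$. For $x\in F_1$ one has
\[\phi_y(x)=\sum_{k\ge0}\partial^{[k]}(x)\,y^k\;,\qquad v(\partial^{[k]}x)\ge v(x)\;,\qquad\partial^{[1]}=\partial=u\,\frac{d}{du}\;.\]
The wild inertia subgroup of $G$ contains $\tau=\phi_X$. It also contains an element $\sigma$ which fixes $X$ and $u$ and has infinite order on $F_0$.

Suppose that $E\subseteq L^\flat$ is closed, $G$-stable and discretely valued, with dense perfection. Its residue field has transcendence degree one over $\mathbb F_p$, so $[E:E^p]\le p^2$.

\begin{para}{\it Reduction to $E\subseteq F_1$.}
The argument is that of the decompletion results of \cite{BR}. If $a\ne0$ has denominator $p^j$, then $\tau-1$ raises all valuations on $F_1u^a$ by exactly $v(X)/p^j$. On $E$ it raises valuations by at least $\mu(\tau)>0$. Applying high powers of $\tau-1$, we see that elements of $E$ have no component in $F_1u^a$ once $v(X)/p^j<\mu(\tau)$. So $E\subseteq F_1^{1/p^j}$ for some $j$.

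On the other hand, $E$ is not contained in the closures of all the fields $F_0(u^{p^k})$, as one sees on residue fields. Replacing $E$ by $E^{p^k}$ for a suitable $k\in\Z$, we may thus assume that $E\subseteq F_1$ and that there is $x\in E$ with $\partial x\ne0$.
\end{para}

\begin{para}{\it $E$ contains $X^{p^n}$ for large $n$.}
The series $h(y)=\phi_y(x)-x=\sum_{k\ge1}h_ky^k$ has $h_1\ne0$, so it is invertible near $0$. Put
\[\Pi(z)=h\big(h^{-1}(z)^p\big)=\sum_{k\ge1}\pi_kz^{pk}\;.\]
The elements $z_n=h(X^{p^n})=\tau^{p^n}(x)-x$ lie in $E$ and tend to $0$. For large $n$ they are nonzero and satisfy $\Pi(z_n)=z_{n+1}$. As $E$ is closed, it follows by induction that all $\pi_k$ lie in $E$.

Compare the coefficients of $y^{pk}$ in $h(y^p)=\Pi(h(y))$. This shows that $h_k-\pi_1h_k^p$ is a polynomial over $E$ in $h_1,\dots,h_{k-1}$. Now $E$ is separably closed in its completed perfection. By induction all $h_k$ lie in $E$. Hence $X^{p^n}=h^{-1}(z_n)\in E$ for large $n$.
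\end{para}

\begin{para}{\it The contradiction.}
Choose $k\in\Z$ such that $X'=X^{p^k}$ lies in $E$ but not in $E^p$. Since $\partial X'=0\ne\partial x$, the pair $(X',x)$ is a $p$-basis of $E$. Let $g=\sigma^{p^n}$ and $y=h^{-1}(gx-x)$. Both $\mu(g)$ and $v(y)$ tend to infinity with $n$, and so does $\mu(g,\phi_y)$. By construction $g$ and $\phi_y$ agree on $X'$ and on $x$. By \ref{control} they agree on $E$ when $n$ is large, hence on $L^\flat$. But $\phi_y$ is the identity on $F_0$, and $g$ is not. \qed
\end{para}

\begin{thebibliography}{99}

\bibitem{Abr} V.~Abrashkin. An analogue of the field-of-norms functor and of the Grothendieck conjecture. {\em J. Algebraic Geom.}, 16, 2007.

\bibitem{And} F.~Andreatta. Generalized ring of norms and generalized $(\phi,\Gamma)$-modules. {\em Ann. Sci. \'Ecole Norm. Sup.}, 39, 2006.

\bibitem{Ax} J.~Ax. Zeros of polynomials over local fields. The Galois action. {\em J. Algebra}, 15, 1970.

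\bibitem{BCH} R.~Bellovin, H.~Cai and S.~Howe. Characterizing perfectoid covers of abelian varieties. Preprint, 2025.

\bibitem{Ber} L.~Berger. Lifting the field of norms. {\em J. \'Ec. polytech. Math.}, 1:29--38, 2014.

\bibitem{BR} L.~Berger and S.~Rozensztajn. Decompletion of cyclotomic perfectoid fields in positive characteristic. {\em Ann. H. Lebesgue}, 5, 2022.

\bibitem{Bri} O.~Brinon. Une g\'en\'eralisation de la th\'eorie de Sen. {\em Math. Ann.}, 327:793--813, 2003.

\bibitem{CS} A.~Carter and M.~Strauch. Lubin-Tate deformation spaces and fields of norms. arXiv:1605.00615.

\bibitem{Far} L.~Fargues. Groupes analytiques rigides $p$-divisibles. {\em Math. Ann.}, 374, 2019.

\bibitem{Fon} J.-M.~Fontaine. Formes diff\'erentielles et modules de Tate des vari\'et\'es ab\'eliennes sur les corps locaux. {\em Invent. Math.}, 65, 1982.

\bibitem{GR} O.~Gabber and L.~Ramero. {\em Almost ring theory}. Lecture Notes in Math. 1800, Springer, 2003.

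\bibitem{He} T.~He. Perfectoidness via Sen theory and applications to Shimura varieties. arXiv:2407.14488.

\bibitem{Hyo} O.~Hyodo. On the Hodge-Tate decomposition in the imperfect residue field case. {\em J. Reine Angew. Math.}, 365:97--113, 1986.

\bibitem{JK} F.~Jahnke and K.~Kartas. Beyond the Fontaine-Wintenberger theorem. {\em J. Amer. Math. Soc.}, 2025.

\bibitem{Ohk} S.~Ohkubo. On Lie algebras arising from $p$-adic representations in the imperfect residue field case. arXiv:1307.8107.

\bibitem{Poy} L.~Poyeton. Formal groups and lifts of the field of norms. {\em Algebra Number Theory}, 16, 2022.

\bibitem{QY} T.~Qiu and J.~Yu. On the surjectivity of the geometric Sen map of perfectoid torsors. arXiv:2609.08287.

\bibitem{RC} J.~E.~Rodr\'iguez Camargo. Geometric Sen theory over rigid analytic spaces. arXiv:2205.02016.

\bibitem{Scholl} A.~J.~Scholl. Higher fields of norms and $(\phi,\Gamma)$-modules. {\em Doc. Math.}, Extra Vol.:685--709, 2006.

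\bibitem{SW} P.~Scholze and J.~Weinstein. Moduli of $p$-divisible groups. {\em Camb. J. Math.}, 1, 2013.

\bibitem{Sen} S.~Sen. Ramification in $p$-adic Lie extensions. {\em Invent. Math.}, 17, 1972.

\bibitem{Tate} J.~Tate. $p$-divisible groups. In {\em Proc. Conf. Local Fields}, pages 158--183. Springer, 1967.

\bibitem{Win} J.-P.~Wintenberger. Le corps des normes de certaines extensions infinies de corps locaux; applications. {\em Ann. Sci. \'Ecole Norm. Sup.}, 16, 1983.

\bibitem{Yuan} Y.~Yuan. Non-liftability of the field of norms of the $p$-adic false Tate curve extension. arXiv:2610.35006.

\bibitem{Zink} T.~Zink. On the slope filtration. {\em Duke Math. J.}, 109, 2001.

\end{thebibliography}

\end{document}
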